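\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cX{\mathcal{X}}
\newcommand{\leg}[2]{\bigl(\frac{#1}{#2}\bigr)}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}

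\title{Points of bounded degree on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the least degree of a closed point on a $K3$ surface over an arbitrary field of characteristic zero. We show that it is at most $1128$ if the Picard rank is at least two, and that it is bounded by an absolute constant if the geometric Picard rank is at least two. With no assumption on the Picard rank, we bound it for all degrees of the polarization outside a set of arbitrarily small density. In geometric Picard rank one, and again outside such a set, points of bounded degree are Zariski dense over the ground field itself. The points are built from the tangent bundle of a Fourier--Mukai partner.
\end{abstract}

\maketitle

\section*{Introduction}

This note shows that most $K3$ surfaces have a closed point whose degree is bounded independently of the ground field and of the polarization.

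Let $X$ be a $K3$ surface over a field $k$ of characteristic zero. The class $c_2(X)$ is a zero-cycle of degree $24$, so the greatest common divisor of the degrees of the closed points of $X$ divides $24$. This gives no bound on the \emph{least} such degree, and we consider the problem of bounding it by an absolute constant. Geometrically, the question is whether every fibration in $K3$ surfaces has a rational multisection of bounded degree. Intersecting two ample curves only gives a bound which grows with their degree. Our first result solves the problem as soon as there are two independent divisor classes.

\begin{thmIntr}\label{ranktwo}
Let $X$ be a $K3$ surface over a field of characteristic zero. If $\Pic(X)$ has rank at least two, then $X$ has a closed point of degree at most $1128$. Consequently there is an absolute constant $C$ such that $X$ has a closed point of degree at most $C$ whenever its geometric Picard rank is at least two.
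\end{thmIntr}

A \emph{polarization of degree $2d$} will be a Galois-invariant primitive ample class $L\in\Pic(X_{\bar k})$ with $L^2=2d$. The next theorem applies in every Picard rank, and in particular to the generic fibre of the universal family over the moduli space.

\begin{thmIntr}\label{almostall}
For every $\epsilon>0$ there are an integer $N$ and a set $\cD$ of positive integers, of upper density at most $\epsilon$, with the following property. If $d\notin\cD$, then every polarized $K3$ surface of degree $2d$ over a field of characteristic zero has a closed point of degree at most $N$.
\end{thmIntr}

In Picard rank one we obtain many such points.

\begin{thmIntr}\label{dense}
For every $\epsilon>0$ there are an integer $N$ and a set $\cD$, of upper density at most $\epsilon$, with the following property. Let $X$ be a $K3$ surface of geometric Picard rank one and degree $2d$ over a field $k$ of characteristic zero, with $d\notin\cD$. Then $X$ is dominated over $k$ by a cover of $\bP^2_k$ of degree at most $N$. In particular, the closed points of degree at most $N$ are Zariski dense in $X$.
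\end{thmIntr}

These results fall short of a complete solution in one case. In geometric Picard rank one we do not obtain a single bound valid for all $d$, since $N$ grows as $\epsilon$ tends to zero.

The problem of passing from zero-cycles to points of small degree goes back to Coray's work on cubic surfaces \cite{coray}, extended to other del Pezzo surfaces by Colliot-Th\'el\`ene \cite{ct}. Del Pezzo surfaces form a bounded family, so there the existence of some uniform bound is clear. Varieties with trivial canonical bundle do not, and for curves of genus one there is no uniform bound \cite{langtate}. The index of a $K3$ surface was studied by Hassett and Tschinkel \cite{ht}. Points of bounded degree are easy to find on an elliptic $K3$ surface, on the singular fibres, or when $X^{[2]}$ contains a Lagrangian plane. In Picard rank one the latter happens only for a set of degrees of density zero. We are not aware of earlier uniform bounds outside special cases of this kind.

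In the terminology of Viray and Vogt \cite{virayvogt}, Theorem~\ref{dense} bounds the minimum of the density degree set of $X/k$; see \cite{primer} for the relation with measures of irrationality. The closest earlier result is due to Moretti \cite{moretti}. He proves that a complex $K3$ surface of Picard rank one is dominated by a double plane, and that over a number field its quadratic points become dense after a finite extension, whose degree is not controlled. Theorem~\ref{dense} has a larger constant but needs no extension. Its proof combines Theorem~\ref{almostall} with Moretti's construction of surfaces in $X^{[2]}$ and his incidence computation.

All three theorems rest on an arithmetic criterion. We call a pair $(r,s)$ of coprime positive integers \emph{admissible} if
\[
24\mid r+s,\qquad \tfrac1{10}\le \tfrac sr\le 10 .
\]
We say that $(r,s)$ \emph{splits} $d$ if there are integers $z,y$ with
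\begin{equation}\label{pell}
z^2-4rs\,d\,y^2=1,\qquad z\equiv1\pmod r,\qquad z\equiv-1\pmod s. \tag{$*$}
\end{equation}
Both notions are symmetric in $r$ and $s$. Our main result is the following.

\begin{thmIntr}\label{mainthm}
Let $(X,L)$ be a polarized $K3$ surface of degree $2d\geq4$ over a field $k$ of characteristic zero. If an admissible pair $(r,s)$ splits $d$, then $X^{[rs+1]}$ has a $k$-point. In particular, $X$ has a closed point of degree at most $rs+1$.
\end{thmIntr}

The smallest admissible pair is $(5,19)$, and it already covers a quarter of all primes.

\begin{corIntr}\label{primes}
If $d$ is a prime congruent to $3$ or $7$ modulo $20$, then every polarized $K3$ surface of degree $2d$ in characteristic zero has a closed point of degree at most $96$.
\end{corIntr}

Let us explain where the points come from. Every $K3$ surface $Y$ has two bundles which are defined over the ground field and whose invariants do not depend on the degree, namely $\cO_Y$ and $T_Y$. Their extensions give rational points on the moduli spaces $M_Y(r,0,-s)$ of sheaves with trivial determinant. These spaces were considered by Markman \cite{markman}, and in general they are not birational to Hilbert schemes. However, a solution of \eqref{pell} produces a Fourier--Mukai partner $Y$ of $X$ such that $M_Y(r,0,-s)$ is birational to $X^{[rs+1]}$, and the Lang--Nishimura lemma carries the rational point across. It remains to solve \eqref{pell}. In Picard rank two we may vary $d$ among the values of a binary form, and strong approximation applies. In Picard rank one we vary $(r,s)$ instead, and we bound the exceptions with a sieve.

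Section~\ref{sec:moduli} contains the facts we need on moduli of sheaves, and Section~\ref{sec:main} proves Theorem~\ref{mainthm}. Section~\ref{sec:pell} studies \eqref{pell} and uses no geometry. The remaining statements are deduced in Section~\ref{sec:applications}.

\section{Moduli of sheaves with trivial determinant}\label{sec:moduli}

Throughout, $k$ is a field of characteristic zero. Algebraic statements quoted for complex varieties are used over $\bar k$ by the Lefschetz principle. In this section all $K3$ surfaces are defined over $k$ and have geometric Picard rank one.

\subsection{The Mukai lattice}

Write $\Pic(X_{\bar k})=\bZ L$, with $L$ ample and $L^2=2d$. The algebraic Mukai lattice $\bZ\oplus\bZ L\oplus\bZ$ carries the pairing
\[
\langle(\rho,D,\chi),(\rho',D',\chi')\rangle=D\cdot D'-\rho\chi'-\rho'\chi,
\]
and the Galois group acts trivially on it. Let $v$ be a primitive vector of positive rank with $v^2\geq0$. Since the Hilbert polynomial determines the Mukai vector, every Gieseker semistable sheaf with vector $v$ is stable, and the moduli space $M_X(v)$ of these sheaves is defined over $k$. For instance $X^{[n]}=M_X(1,0,1-n)$. We use the following results.

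\begin{enumerate}
\item[(M1)] The variety $M_X(v)$ is smooth, projective and geometrically integral. If $v^2>0$, it is irreducible symplectic, and Mukai's homomorphism $v^\perp\to\Pic(M_X(v)_{\bar k})$ is an isomorphism \cite{yoshioka}.
\item[(M2)] If $v^2=0$ and $\langle v,v'\rangle=-1$ for some $v'$, then $Y=M_X(v)$ is a $K3$ surface. Moreover there is an equivalence $D^b(X_{\bar k})\simeq D^b(Y_{\bar k})$ sending $v$ to $(0,0,1)$; see \cite{mukai} and \cite[Chapters 10 and 16]{huybrechts}.
\item[(M3)] If an equivalence $D^b(X_{\bar k})\simeq D^b(Y_{\bar k})$ sends $v$ to $v'$, both primitive of positive rank and positive square, then $M_X(v)$ and $M_Y(v')$ are birational over $\bar k$ \cite[Cor.~1.3]{bayermacri}.
\end{enumerate}

Birational maps from a Hilbert scheme descend to the ground field.

\begin{lem}\label{descent}
Assume $d\geq2$ and $n\geq2$. Then every birational map $f\colon X^{[n]}_{\bar k}\dashrightarrow M_Y(v)_{\bar k}$ is defined over $k$.
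\end{lem}

\begin{proof}
Mukai's homomorphism is computed from a quasi-universal family and does not depend on the choice of this family. It is therefore Galois-equivariant, and by (M1) the Galois group acts trivially on the Picard groups of both varieties. Hence, for every $\sigma$ in the Galois group, the birational self-map $g=f^{-1}\circ{}^\sigma\! f$ acts trivially on $\Pic(X^{[n]}_{\bar k})$. It is an isomorphism in codimension one and fixes an ample class, so it is an automorphism.

To show that $g$ is the identity we may work over $\bC$. Write $H^2(X^{[n]},\bZ)=H^2(X,\bZ)\oplus\bZ\delta$. The isometry $g^*$ fixes $\delta$ and $L$. The transcendental lattice has odd rank $21$, so $g^*$ acts on it by $\pm1$ \cite[Chapter 3, Cor.~3.5]{huybrechts}. Since $H^2(X,\bZ)$ is unimodular and $L$ is fixed, the action on the discriminant group $\bZ/2d$ is trivial. As $d\geq2$, the sign is $+1$. Thus $g$ acts trivially on $H^2(X^{[n]},\bZ)$, and it is the identity by \cite[Prop.~10]{beauville}.
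\end{proof}

\subsection{Extensions of the tangent bundle}

The following proposition is the source of all our points. Its proof reduces the stability of a sheaf to that of a Kronecker module, in the sense of King \cite{king}.

\begin{prop}\label{tangent}
If $(r,s)$ is admissible, then $M_Y(r,0,-s)$ has a $k$-point for every $Y$.
\end{prop}

\begin{proof}
Put $a=(r+s)/24$ and $b=r-2a$, so that $r=2a+b$ and $s=22a-b$. The integers $a$ and $b$ are coprime. The ratio $b/a=2(11r-s)/(r+s)$ lies between $2/11$ and $218/11$, so $b>0$ and
\begin{equation}\label{kronecker}
a^2+b^2\le 20ab.
\end{equation}
The tangent bundle $T=T_Y$ is slope stable \cite[Chapter 9, \S4]{huybrechts}, and $H=H^1(Y,T)$ has dimension $20$. Let $A$ and $B$ be $k$-vector spaces of dimensions $a$ and $b$. A linear map $\xi\colon B\to H\otimes A$ defines an extension
\[
0\longrightarrow T\otimes A\longrightarrow\cE\longrightarrow\cO_Y\otimes B\longrightarrow0,
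\]
with Mukai vector
\[
v(\cE)=a(2,0,-22)+b(1,0,1)=(r,0,-s).
\]
We show that $\cE_{\bar k}$ is Gieseker stable for $\xi$ in a dense open subset of $\Hom(B,H\otimes A)_{\bar k}$. This suffices because $k$ is infinite.

From now on we work over $\bar k$. Call a pair of subspaces $A'\subset A$, $B'\subset B$, of dimensions $a'$ and $b'$, a \emph{submodule} if $\xi(B')\subset H\otimes A'$. We claim that for general $\xi$ every submodule other than $(0,0)$ and $(A,B)$ satisfies
\begin{equation}\label{slope}
b'/b<a'/a.
\end{equation}
Equality is excluded by coprimality. Suppose that $\lambda=a'/a$ is smaller than $\mu=b'/b$. A fixed pair is a submodule for $\xi$ in a linear subspace of codimension $20b'(a-a')$. The pairs vary in a product of Grassmannians, whose dimension is
\[
a^2\lambda(1-\lambda)+b^2\mu(1-\mu)<(a^2+b^2)\mu(1-\lambda)\le 20b'(a-a')
\]
by \eqref{kronecker}. This proves the claim.

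The bundle $\cE$ is slope semistable of degree zero, so we only have to test proper nonzero saturated subsheaves $F\subset\cE$ of degree zero. Put $F'=F\cap(T\otimes A)$ and $F''=F/F'\subset\cO_Y\otimes B$. Both have nonpositive degree, hence degree zero. A saturated subsheaf of degree zero in a polystable bundle of degree zero is a direct summand \cite[Cor.~1.6.11]{huybrechtslehn}. Therefore $F'=T\otimes A'$, and $F''$ has finite colength in $\cO_Y\otimes B'$, for some subspaces $A'$ and $B'$. Now $F''$ is saturated in the vector bundle $\cE/F'$, so it is reflexive and equals $\cO_Y\otimes B'$. Its inclusion in $\cE/F'$ shows that $(A',B')$ is a submodule.

We conclude that $v(F)=(2a'+b',0,b'-22a')$. The quotient $(b'-22a')/(2a'+b')$ is a strictly increasing function of $b'/a'$. By \eqref{slope}, the reduced Hilbert polynomial of $F$ is smaller than that of $\cE$.
\end{proof}

For $(r,s)=(5,19)$ the bundle $\cE$ is an extension of $\cO_Y^{\oplus3}$ by $T_Y$.

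\section{Proof of the main theorem}\label{sec:main}

Let $(r,s)$ be an admissible pair which splits $d\geq2$, and put $n=rs+1$.

\subsection{The case of Picard rank one}

Assume first that $\Pic(X_{\bar k})=\bZ L$. The integers $r$ and $s$ are odd and larger than $1$. Hence a solution of \eqref{pell} has $z$ odd and $|z|>1$. Exchanging $r$ with $s$ and $z$ with $-z$ if necessary, we may assume $z>1$. The positive integers
\[
\alpha=\frac{z+1}{2s},\qquad \beta=\frac{z-1}{2r}
\]
satisfy $s\alpha-r\beta=1$ and $\alpha\beta=dy^2$. Consider the Mukai vectors
\[
w_1=(\alpha,-ryL,r^2\beta),\qquad w_2=(\beta,-syL,s^2\alpha).
\]
A direct computation gives
\begin{equation}\label{plane}
w_1^2=w_2^2=0,\qquad \langle w_1,w_2\rangle=-(s\alpha-r\beta)^2=-1,\qquad sw_1-rw_2=(1,0,1-n).
\end{equation}

By (M2), $Y=M_X(w_1)$ is a $K3$ surface over $k$, and there is an equivalence $D^b(X_{\bar k})\simeq D^b(Y_{\bar k})$ sending $w_1$ to $(0,0,1)$. In particular $Y$ has geometric Picard rank one. By \eqref{plane} the image of $w_2$ is isotropic of rank one, so it has the form $(1,D,D^2/2)$. After tensoring with $\cO(-D)$ it becomes $(1,0,0)$, while $(0,0,1)$ is unchanged. Composing with a shift, we obtain an equivalence which sends
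\[
(1,0,1-n)\longmapsto(r,0,-s).
\]
By (M3) and Lemma~\ref{descent}, the varieties $X^{[n]}$ and $M_Y(r,0,-s)$ are birational over $k$. The second has a $k$-point by Proposition~\ref{tangent}. By the Lang--Nishimura lemma \cite[Thm.~3.6.11]{poonen}, having a $k$-point is a birational invariant of smooth projective varieties. Hence $X^{[n]}(k)\neq\emptyset$.

\subsection{The general case}

Let $(X,L)$ be arbitrary. Some positive multiple $L'$ of $L$ is the class of a line bundle on $X$. In characteristic zero the universal deformation of $(X,L')$ has base $\Omega=k[[t_1,\dots,t_{19}]]$, with tangent space $c_1(L)^\perp\subset H^1(X,T_X)$. Since $L'$ is ample, it is the completion of a smooth projective family $\cX$ over $\Omega$. Let $K$ be the fraction field of $\Omega$.

The surface $\cX_{\bar K}$ has Picard rank one. Indeed, the derivations $\partial/\partial t_i$ extend to $\bar K$, and their Kodaira--Spencer classes span a subspace of dimension $19$ in $H^1(T_{\cX_{\bar K}})$. This subspace is orthogonal to every divisor class, and $\Pic(\cX_{\bar K})\otimes\bar K$ injects into the dual space $H^1(\Omega^1_{\cX_{\bar K}})$, of dimension $20$. The specialization map on geometric Picard groups has torsion-free cokernel in characteristic zero. Hence the ample generator of $\Pic(\cX_{\bar K})$ specializes to $L$ and has square $2d$.

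By the previous case, the relative Hilbert scheme $\cX^{[n]}$ has a $K$-point. It is proper over $\Omega$. Setting $t_{19},\dots,t_1$ equal to zero one at a time, and applying the valuative criterion at each step, we obtain a $k$-point of $X^{[n]}$. This proves Theorem~\ref{mainthm}.

\section{Solving the Pell equation}\label{sec:pell}

\subsection{A first example}

We start with the classical factorization of the Pell equation, due to Legendre and Dirichlet.

\begin{lem}\label{legendre}
Let $m>1$ be squarefree, and let $\eta=x+y\sqrt m$ be the smallest solution of $x^2-my^2=1$ in positive integers. Write
\[
2x+2=m_1u_1^2,\qquad 2x-2=m_2u_2^2,
\]
with $m_1,m_2$ squarefree and $u_1,u_2>0$. Then $m_1m_2\in\{m,4m\}$, $m_1>1$, and
\begin{equation}\label{factor}
m_1u_1^2-m_2u_2^2=4,\qquad (1+\eta)^2=m_1u_1^2\,\eta .
\end{equation}
\end{lem}

\begin{proof}
The identities are immediate. The first shows that $\gcd(m_1,m_2)\le2$, and $m_1m_2/m$ is a rational square, so $m_1m_2\in\{m,4m\}$. Suppose $m_1=1$. Then $u_1$ is even, and $\eta$ is the square of $u_1/2+(y/u_1)\sqrt m$. This element has norm one, so $m(y/u_1)^2$ is an integer and hence so is $y/u_1$. This contradicts the minimality of $\eta$.
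\end{proof}

\begin{proof}[Proof of Corollary~\ref{primes}]
Apply the lemma to $m=95d$. As $m\equiv1\pmod 4$, the integer $x$ is odd and $y$ is even. Thus $z=\pm x$ solves the equation in \eqref{pell} for $(r,s)=(5,19)$. The integers $(x\pm1)/2$ are coprime, so $m_1m_2=95d$.

Suppose $95\mid m_2$. Then $m_1=d$, and \eqref{factor} makes $d$ a square modulo $5$. Suppose $95\mid m_1$. Then $m_2$ is $1$ or $d$, and \eqref{factor} makes $-1$ a square modulo $19$, or $-d$ a square modulo $5$. All three conclusions are false. Hence one of the primes $5$ and $19$ divides $x+1$, and the other divides $x-1$. So $(5,19)$ splits $d$, and Theorem~\ref{mainthm} applies.
\end{proof}

\subsection{Values of a binary form}

When $d$ varies among the values of a binary form, \eqref{pell} becomes an affine quadric surface. We use two standard facts about an indefinite ternary quadratic space $V$ over $\bQ$. Every nonzero rational number is the spinor norm of an element of $\SO(V)$ \cite[101:8]{omeara}. The group $\Spin(V)$ satisfies strong approximation, that is, its rational points are dense in its finite adelic points \cite[104:4]{omeara}.

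\begin{prop}\label{binary}
Let $\Lambda$ be an even lattice of signature $(1,1)$. There are primitive vectors $L\in\Lambda$, with $L^2=2d$ positive and arbitrarily large, such that $(23,25)$ or $(23,49)$ splits $d$.
\end{prop}

\begin{proof}
Let $V=\bQ e\oplus\Lambda_\bQ$, with the quadratic form
\[
Q(ze+D)=z^2-46D^2 .
\]
Choose $u\in e^\perp$ with $c=Q(u)\neq0$, and write $e^\perp\simeq\langle c,-c\Delta\rangle$. The product $\tau$ of the reflections in $e$ and $u$ sends $e$ to $-e$ and has spinor norm $c$. The stabilizer of $e$ in $\SO(V)$ is $\SO(e^\perp)$. Over $\bQ_p$, its spinor norms are the elements $x$ whose Hilbert symbol $(x,\Delta)_p$ equals $1$.

Among the three nonempty subsets of $\{5,7\}$ there is one, say $\Sigma$, with $\prod_{p\in\Sigma}(c,\Delta)_p=1$. By \cite[Chapter III, Thm.~4]{serre} there is $\theta\in\bQ^*$ such that $(\theta,\Delta)_p$ equals $(c,\Delta)_p$ for $p\in\Sigma$ and equals $1$ at all other places. Choose $g_0\in\SO(V)$ of spinor norm $\theta$, and put $e_0=g_0e$.

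Set $\tau_p=\tau$ for $p\in\Sigma$ and $\tau_p=1$ otherwise. For every $h\in\SO(e^\perp)(\bQ_p)$, the rotation $\tau_phg_0^{-1}$ sends $e_0$ to $\tau_pe$. By the choice of $\theta$, we can pick $h$ so that this rotation has trivial spinor norm. Hence the orbit
\[
O_p=\Spin(V)(\bQ_p)\cdot e_0
\]
contains $-e$ if $p\in\Sigma$, and contains $e$ if $p\notin\Sigma$.

Let $\ell>23$ be any of the infinitely many primes at which $\Lambda$ is isotropic. The orbit $O_\ell$ is an open neighbourhood of $e$ in the quadric $Q=1$. It therefore contains an $\ell$-integral point $ze+D$ for which $D^2$ has odd valuation.

The vector $e_0$ is integral at almost all primes. By strong approximation, the orbit $\Spin(V)(\bQ)\cdot e_0$ contains a vector $ze+D$ which is integral at every prime, and which is as close as we like to $\tau_pe$ at $p=5,7,23$ and to the chosen point at $\ell$. Thus we may assume that
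\[
z\in\bZ,\qquad D\in35\Lambda,\qquad z\equiv1\pmod{23},\qquad z\equiv-1\pmod{q^2}\quad\text{for }q\in\Sigma,
\]
and that $D^2$ has odd valuation at $\ell$. Fix $q\in\Sigma$ and write $D=qyL$, with $L$ primitive and $L^2=2d$. The equation $Q(ze+D)=1$ becomes \eqref{pell} for the pair $(23,q^2)$. Finally $d>0$ because $|z|>1$, and $d$ is divisible by $\ell$, which was arbitrarily large.
\end{proof}

\subsection{Almost all degrees}

For fixed $d$ we need some control on the residues of the integers $m_1,m_2$ of Lemma~\ref{legendre}. We get it by counting all the pairs which satisfy the local conditions imposed by \eqref{factor}. This count is a variant, with congruence conditions, of those of Serre \cite{serrebr} and Friedlander--Iwaniec \cite{fi} for conics with a rational point. It is also close to the first moment computed by Fouvry and Kl\"uners \cite{fk}. We include the proof.

\begin{lem}\label{sieve}
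Let $\cQ$ be a set of $t$ primes, all at least $17$. Let $\cB$ be the set of pairs $(m_1,m_2)$ of positive squarefree integers, with $m_1>1$, such that
\begin{enumerate}
\item[(i)] $\leg{m_1}{p}\neq-1$ for every odd prime $p\mid m_2$, and $\leg{-m_2}{p}\neq-1$ for every odd prime $p\mid m_1$;
\item[(ii)] no $q\in\cQ$ satisfies $\leg{m_1}{q}=\leg{m_2}{q}=-1$.
\end{enumerate}
Then, for an absolute constant $C_0$,
\[
\limsup_{R\to\infty}\frac1R\,\#\{(m_1,m_2)\in\cB:\ m_1m_2\le R\}\le C_0\,(5/6)^t .
\]
\end{lem}

\begin{proof}
All implied constants are absolute. We claim that there is $M_0\geq3$, depending on $\cQ$, such that
\begin{equation}\label{box}
\#\bigl(\cB\cap([1,M_1]\times[1,M_2])\bigr)\ll(5/6)^t\,\frac{M_1M_2}{\sqrt{\log M_1\log M_2}}\qquad\text{for }M_1,M_2\geq M_0 .
\end{equation}
Let us first deduce the lemma. For fixed $m_1$, condition (i) prevents $m_2$ from being divisible by any prime in a set of positive density, so $m_2$ lies in a set of density zero. The same holds with the roles exchanged. Hence the pairs with $\min(m_1,m_2)<M_0$ contribute $o(R)$. The other pairs are covered by the boxes with $M_1=2^{i+1}$ and $M_2=R/2^i$, both at least $M_0$. The sum of $(\log M_1\log M_2)^{-1/2}$ over these boxes is bounded, and the lemma follows.

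To prove \eqref{box} we use Selberg's sieve in the following form \cite[\S3.1 and Lemma 4.1]{hr}. Suppose that for each $p$ in a set of odd primes $p\le w$ we are given a subset $U_p\subset(\bZ/p)^j$ of density $\omega_p\le1/p$. Then there are real numbers $\lambda_e$, indexed by the squarefree products $e\le w$ of these primes, with $\lambda_1=1$ and $|\lambda_e|\le1$, such that the periodic function
\[
\Bigl(\sum_e\lambda_e\prod_{p\mid e}\mathbf 1_{U_p}\Bigr)^2
\]
on $\bZ^j$ has mean value $\ll\prod_p(1-\omega_p)$. This function is nonnegative, and it equals $1$ at the points which avoid all the $U_p$. We denote mean values by a bar.

Assume $M_1\le M_2$. In the opposite case one exchanges the two variables, and uses $-m_2$ in place of $m_1$ in the second sieve below. We take $M_0$ larger than $P=\prod_{q\in\cQ}q$.

First sieve the pairs $(m_1,m_2)$ by the odd primes $p\notin\cQ$ up to $w_1=M_1^{1/20}$. Condition (i) excludes a set of density $(p-1)/p^2$ modulo $p$. Let $W$ be the product of the resulting function with the indicator function of condition (ii). Then
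\begin{equation}\label{firstmean}
\overline W\ll\frac1{\log M_1}\prod_{q\in\cQ}\frac{1-(q-1)^2/(4q^2)}{1-1/q}\le\frac{(5/6)^t}{\log M_1}.
\end{equation}

Next fix a squarefree $m_1$ with $1<m_1\le M_1$, and let $\chi$ be the quadratic character of $\bQ(\sqrt{m_1})$. Sieve the integers $m_2$ by removing the multiples of the primes $p$ with $\chi(p)=-1$ and $M_1<p\le w_2=M_2^{1/20}$. Let $W_{m_1}$ be the resulting function. We claim that
\begin{equation}\label{secondmean}
\overline{W_{m_1}}\ll\sqrt{\log M_1/\log M_2}.
\end{equation}
This is clear if $w_2\le M_1$, when $W_{m_1}=1$. Otherwise, recall that
\[
\sum_{p\le w}\frac{\chi(p)}p=\log L\Bigl(1+\frac1{\log w},\chi\Bigr)+O(1),
\]
and that $-(L'/L)(\sigma,\chi)\le O(\log M_1)$ for $1<\sigma\le2$ \cite[Chapter 14]{davenport}. Integrating the latter bound from $1+1/\log w_2$ to $1+1/\log M_1$, we find that $\sum_{M_1<p\le w_2}\chi(p)/p$ is bounded above. Hence the sum of $1/p$ over the sieving primes is at least $\frac12\log(\log M_2/\log M_1)-O(1)$. This gives \eqref{secondmean}.

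The left-hand side of \eqref{box} is at most
\[
\sum_{m_1}\ \sum_{m_2\le M_2}W(m_1,m_2)\,W_{m_1}(m_2),
\]
where $m_1$ runs over the squarefree integers in $(1,M_1]$. For fixed $m_1$, the summand is a combination of at most $w_1^2w_2^2$ indicator functions of period at most $Pw_1^2w_2^2$, with coefficients bounded by $1$. Its two factors have coprime periods. So the inner sum equals
\[
M_2\,\overline{W(m_1,\cdot)}\;\overline{W_{m_1}}+O(Pw_1^4w_2^4).
\]
In the same way, the sum of the nonnegative numbers $\overline{W(m_1,\cdot)}$ over all $m_1\le M_1$ is $M_1\overline W+O(Pw_1^4)$. By \eqref{firstmean} and \eqref{secondmean}, the left-hand side of \eqref{box} is
\[
\ll M_2\sqrt{\frac{\log M_1}{\log M_2}}\left(\frac{(5/6)^tM_1}{\log M_1}+PM_1^{1/5}\right)+PM_1M_2^{2/5}.
\]
For $M_0$ large in terms of $\cQ$, this gives \eqref{box}.
\end{proof}

\begin{prop}\label{density}
For every $\epsilon>0$ there is a finite set of admissible pairs such that the integers $d$ split by none of them have upper density at most $\epsilon$.
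\end{prop}

\begin{proof}
Choose an integer $f_0\geq3/\epsilon$, and then $\nu\geq4$ with $2^{\nu-2}\geq f_0^2$. Let $r\equiv-1\pmod{24}$ be a large prime. Let $\cQ$ be the set of primes $q\equiv1\pmod{2^\nu}$ with $\sqrt r\le q\le3\sqrt r$. The pairs $(r,q^2)$ with $q\in\cQ$ are admissible. By the prime number theorem in arithmetic progressions, $t=\#\cQ$ grows like $\sqrt r/\log r$. We can therefore fix $r$ so that
\[
1/r\le\epsilon/3,\qquad 8C_0\,r\,(5/6)^t\le\epsilon/3 .
\]

Discard the integers $d$ which are divisible by $r$ or by a square larger than $f_0^2$. They have upper density at most $2\epsilon/3$. For the remaining ones write $rd=f^2m$, with $m>1$ squarefree and $f\le f_0$. Let $\eta,m_1,m_2$ be as in Lemma~\ref{legendre}. By \eqref{factor}, the pair $(m_1,m_2)$ satisfies condition (i) of Lemma~\ref{sieve}. Together with $f$ it determines $d$, and $m_1m_2\le4rd/f^2$. Hence the integers $d$ for which it also satisfies (ii) have upper density at most
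\[
\sum_{f\le f_0}\frac{4r}{f^2}\,C_0\,(5/6)^t\le\epsilon/3 .
\]

It remains to show that $(r,q^2)$ splits $d$ if $q\in\cQ$ and $\leg{m_1}{q}=\leg{m_2}{q}=-1$. In this case $m$ is a square modulo $q$, so there is a ring homomorphism $\bZ[\sqrt m]\to\bF_q$. As $-1$ is a square modulo $q$, the first identity in \eqref{factor} shows that $q\nmid u_1$. The second then shows that the image of $\eta$ is not a square. Its order in $\bF_q^*$ is therefore divisible by $2^\nu$.

The ring $\bZ[\sqrt m]/(f)$ has $f^2$ elements, so $\eta^j\equiv1\pmod f$ for some $1\le j\le f^2\le2^{\nu-2}$. Then $\eta^j$ lies in $\bZ[\sqrt{rd}]$, and its order in $\bF_q^*$ is still divisible by $4$. Some power $x'+y'\sqrt{rd}$ of $\eta^j$ has order exactly $4$ in $\bF_q^*$. There it is the opposite of its inverse $x'-y'\sqrt{rd}$, so $q\mid x'$. The integers
\[
z=2x'^2-1=1+2rd\,y'^2,\qquad y=x'y'/q
\]
solve \eqref{pell} for the pair $(r,q^2)$.
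\end{proof}

\section{Applications and questions}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{ranktwo}]
Assume that $\Pic(X)$ has rank at least two. Choose a primitive sublattice $\Lambda\subset\Pic(X_{\bar k})$ of rank two which consists of Galois-invariant classes and contains an ample class. Let $\kappa$ be the absolute value of its discriminant.

Suppose that a primitive $L\in\Lambda$ of positive square is orthogonal to a $(-2)$-class of $\Pic(X_{\bar k})$, and let $\gamma\in\Lambda^*$ be the orthogonal projection of that class. Then $\gamma\neq0$, because no $(-2)$-class is orthogonal to an ample class. Moreover $-2\le\gamma^2<0$, because $\Lambda^\perp$ is negative definite and $\gamma\cdot L=0$. As $\kappa\gamma\in\Lambda$, the generator $L'$ of $L^\perp\cap\Lambda$ satisfies $|L'^2|\le2\kappa^2$. The index of $\bZ L\oplus\bZ L'$ in $\Lambda$ is at most $|L'^2|$. Comparing discriminants gives $L^2\le\kappa|L'^2|\le2\kappa^3$.

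By Proposition~\ref{binary} there is a primitive $L\in\Lambda$ with $L^2=2d>2\kappa^3$ such that $(23,25)$ or $(23,49)$ splits $d$. Both pairs are admissible. Up to sign, $L$ lies in the interior of a Weyl chamber of the positive cone, so its Weyl orbit contains exactly one ample class. The Galois group fixes $L$, normalizes the Weyl group and preserves ampleness. It therefore fixes this ample class, which is a polarization of degree $2d\geq4$. Theorem~\ref{mainthm} gives a closed point of degree at most $23\cdot49+1=1128$.

In general, the Galois group acts on $\Pic(X_{\bar k})$ through a finite subgroup of $\GL_{20}(\bZ)$, which embeds in $\GL_{20}(\bF_3)$. After an extension of degree at most $|\GL_{20}(\bF_3)|$, the Picard rank is thus equal to the geometric Picard rank. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{almostall}]
Take the finite set of pairs given by Proposition~\ref{density}, and let $N$ be the largest value of $rs+1$. Let $\cD$ consist of $1$ and of the integers split by none of these pairs. The statement follows from Theorem~\ref{mainthm}.
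\end{proof}

\noindent{\bf Question.} Is there an absolute bound in geometric Picard rank one? It would follow from a finite list of admissible pairs splitting every $d$, but we see no reason for such a list to exist.

\subsection{Theorem \ref{dense}}

Let $\cD_0$ be the set of $d$ such that $d$ is a square or $x^2-4dy^2=5$ is solvable. In the second case $d$ has no odd prime factor congruent to $\pm2$ modulo $5$. Hence $\cD_0$ has density zero. The next lemma is the construction of \cite[\S\S1--2]{moretti}, carried out over the ground field.

\begin{lem}\label{conic}
Let $X$ be a $K3$ surface over $k$ of geometric Picard rank one and degree $2d$, with $d\notin\cD_0$. There are a $K3$ surface $S$ of geometric Picard rank one and degree $2d$ or $d/2$, a divisor $E\subset X^{[2]}$, and a smooth conic bundle $\varphi\colon E\to S$, all defined over $k$, such that:
\begin{enumerate}
\item[(i)] the subschemes parametrized by any geometric fibre of $\varphi$ sweep out a curve in $X$;
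\item[(ii)] for every curve $\Gamma\subset S$, the subschemes parametrized by $\varphi^{-1}(\Gamma)$ sweep out $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be the class on $X^{[2]}$ induced by $L$, and let $2\delta$ be the class of the Hilbert--Chow divisor. Let $(x,y)$ be the smallest positive solution of $x^2-dy^2=1$. Since $d\notin\cD_0$, the nef and movable cones of $X^{[2]}_{\bar k}$ agree, and they are spanned by $h$ and $h'=xh-dy\delta$ \cite[Prop.~13.1 and Lemma 13.3]{bayermacri}. A multiple of $h'$ defines a divisorial contraction. Its exceptional divisor $E$ has class a positive multiple of $yh-x\delta$, and is a smooth conic bundle over its image $S$, which is a $K3$ surface; see \cite[Thm.~5.7]{bayermacri} and \cite[\S3.1]{vgk}. All of this is defined over $k$, because $h'$ is Galois-invariant.

Geometrically, $S$ is a moduli space of stable objects on $X$ whose Mukai vector $w$ is primitive and isotropic, with $\langle w,(1,0,-1)\rangle\in\{1,2\}$. Its Picard lattice is $w^\perp/\bZ w$. This has rank one and discriminant $2d/i^2$, where $i\in\{1,2\}$ is the divisibility of $w$ in the algebraic Mukai lattice.

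A fibre of $\varphi$ has degree zero on $h'$, hence positive degree on $h$. It is therefore not contracted by the Hilbert--Chow morphism, which gives (i).

Since $S$ has Picard rank one, the class of $\varphi^{-1}(\Gamma)$ is a positive multiple of
\[
(xh-dy\delta)(yh-x\delta)=xy\,h^2-(x^2+dy^2)\,h\delta+dxy\,\delta^2 .
\]
By the incidence computation of \cite[\S1]{moretti}, the universal family over a surface of class $c_0h^2+c_1h\delta+c_2\delta^2$ has degree $2dc_0-c_2$ over $X$. For the class above this number is $dxy>0$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
Let $N_1$ and $\cD_1$ be given by Theorem~\ref{almostall} for $\epsilon/2$. The set
\[
\cD=\cD_0\cup4\cD_0\cup\cD_1\cup4\cD_1\cup16\cD_1
\]
has upper density at most $\epsilon$. Let $X$ have degree $2d$ with $d\notin\cD$. Applying Lemma~\ref{conic} twice, we obtain conic bundles
\[
X^{[2]}\supset E_1\longrightarrow S_1,\qquad S_1^{[2]}\supset E_2\longrightarrow S_2 .
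\]
The surface $S_2$ has degree $2d'$ with $d'\in\{d,d/4,d/16\}$. Since $d'\notin\cD_1$, it has a closed point of degree at most $N_1$. The fibre of $E_2$ over this point becomes isomorphic to $\bP^1$ over a field $k'$ with $[k':k]\le2N_1$.

The generic point of this line is a subscheme of length two of $S_1$, defined over $k'(t_1)$. By (i), one of the points of its support maps to the generic point of a curve $\Gamma\subset S_1$. Its residue field $F_1$ has degree at most $2$ over $k'(t_1)$.

The fibre of $E_1$ over this $F_1$-point becomes isomorphic to $\bP^1$ over a field $F_2$ with $[F_2:F_1]\le2$. Its generic point is a subscheme of length two of $X$, defined over $F_2(t_2)$, and maps to the generic point of the preimage of $\Gamma$ in $E_1$. By (ii), one of the points of its support maps to the generic point of $X$. The residue field $F_3$ of that point contains $k(X)$, and
\[
[F_3:k(t_1,t_2)]\le 2N_1\cdot2\cdot2\cdot2=16N_1 .
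\]
A surface over $k$ with function field $F_3$ dominates $X$ and has degree at most $N=16N_1$ over $\bP^2_k$. Its closed points lying over $\bP^2(k)$ are dense and have degree at most $N$. The same holds for their images in $X$.
\end{proof}

\noindent{\bf Question.} Are points of absolutely bounded degree Zariski dense on every $K3$ surface of geometric Picard rank at least two?

\begin{thebibliography}{99}

\bibitem{bayermacri} A. Bayer and E. Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014), 505--590.

\bibitem{beauville} A. Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in: Classification of algebraic and analytic manifolds, Progr. Math. 39, Birkh\"auser, 1983, 1--26.

\bibitem{primer} N. Chen and O. Martin, \emph{A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem{ct} J.-L. Colliot-Th\'el\`ene, \emph{Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray)}, Enseign. Math. 66 (2020), 447--487.

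\bibitem{coray} D. Coray, \emph{Algebraic points on cubic hypersurfaces}, Acta Arith. 30 (1976), 267--296.

\bibitem{davenport} H. Davenport, \emph{Multiplicative number theory}, third edition, Springer, 2000.

\bibitem{fk} \'E. Fouvry and J. Kl\"uners, \emph{On the $4$-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007), 455--513.

\bibitem{fi} J. Friedlander and H. Iwaniec, \emph{Ternary quadratic forms with rational zeros}, J. Th\'eor. Nombres Bordeaux 22 (2010), 97--113.

\bibitem{vgk} B. van Geemen and G. Kapustka, \emph{Contractions of hyper-K\"ahler fourfolds and the Brauer group}, Adv. Math. 412 (2023), 108814.

\bibitem{hr} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem{ht} B. Hassett and Yu. Tschinkel, \emph{Rational points on K3 surfaces and derived equivalence}, in: Brauer groups and obstruction problems, Progr. Math. 320, Birkh\"auser, 2017, 87--113.

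\bibitem{huybrechts} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{huybrechtslehn} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{king} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford 45 (1994), 515--530.

\bibitem{langtate} S. Lang and J. Tate, \emph{Principal homogeneous spaces over abelian varieties}, Amer. J. Math. 80 (1958), 659--684.

\bibitem{markman} E. Markman, \emph{Integral constraints on the monodromy group of the hyperK\"ahler resolution of a symmetric product of a K3 surface}, Internat. J. Math. 21 (2010), 169--223.

\bibitem{moretti} F. Moretti, \emph{Hyperelliptic curves on K3 surfaces}, arXiv preprint, October 2026.

\bibitem{mukai} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Oxford University Press, 1987, 341--413.

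\bibitem{omeara} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem{poonen} B. Poonen, \emph{Rational points on varieties}, American Mathematical Society, 2017.

\bibitem{serre} J.-P. Serre, \emph{A course in arithmetic}, Springer, 1973.

\bibitem{serrebr} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\mathrm{Br}_2(\bQ(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris S\'er. I Math. 311 (1990), 397--402.

\bibitem{virayvogt} B. Viray and I. Vogt, \emph{Isolated and parameterized points on curves}, arXiv preprint, 2024.

\bibitem{yoshioka} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001), 817--884.

\end{thebibliography}

\end{document}
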